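\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bq}{\mathbf q}
\newcommand{\ve}{\varepsilon}
\newcommand{\mt}{\mathfrak m_3}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{\textsc{Theorem}}[section]
\newtheorem{cor}[theo]{\textsc{Corollary}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\newtheorem{prop}[theo]{\textsc{Proposition}}
\theoremstyle{remark}
\newtheorem{rem}{\textsc{Remark}}[section]
\numberwithin{equation}{section}

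\begin{document}

\title[Anomalous damping in a dipole conserving fluid]{Anomalous damping in a noisy dipole conserving lattice fluid: the dynamical exponent $2+\sqrt d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{GGRL} it was predicted that the hydrodynamics of a fluid conserving mass, momentum and dipole moment breaks down below four dimensions: a wave of wave number $k$ should be damped at a rate $|k|^z$ with $z<4$, and $z$ was estimated to be about $2+d/2$. We determine $z$ for an anharmonic lattice model of such a fluid, irrotational when $d\ge2$, in contact with a conservative thermostat. At fixed anharmonicity, and whenever the equation of state has non-zero curvature, the relaxation time is $|k|^{-z+o(1)}$, with $z=2+\sqrt d$ for $d\le4$ and $z=4$ for $d\ge4$. In particular $z=3$ for the one-dimensional chain.
\end{abstract}

\maketitle

\section{Introduction}

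In low dimension, thermal fluctuations can invalidate the damping laws given by linearized hydrodynamics. For ordinary fluids this happens in dimension $d\le2$, and in dimension one nonlinear fluctuating hydrodynamics predicts the resulting universality classes \cite{S,SS,PSSS}. In recent years much attention has gone to \textit{fracton fluids}, which also conserve the center of mass, or dipole moment. Their sound waves have frequency $|k|^2$ and, in the linear theory, damping rate $|k|^4$. Glorioso, Guo, Rodriguez-Nieva and Lucas \cite{GGRL} argued that this theory is unstable in every dimension $d<4$, including $d=3$, and that it gives way to a new universality class with damping rate $|k|^z$, $z<4$. They proposed the rough estimate $z\approx2+d/2$ and supported it by simulations of one-dimensional chains. The irrotational version of the theory, or fracton superfluid, is studied in \cite{SQGLN}.

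To our knowledge neither the breakdown nor the value of $z$ has been established for any model. A chain with quadratic dispersion is analyzed in \cite{KO}, but it is harmonic. For nonlinear stochastic dynamics the usual tool is the resolvent hierarchy of \cite{LQSY}. In the critical dimension it identifies logarithmic corrections \cite{Y,CET}; see \cite{M} for a recent scaling limit. Below the critical dimension, the upper and lower bounds obtained in this way in \cite{LQSY,QV} have different exponents.

We consider here the anharmonic Hamiltonian chain of \cite{GGRL} and its irrotational extension to $\Z^d$, coupled to a thermostat which respects the conservation of mass, momentum and dipole moment. We prove that
\[
z=3\ \ (d=1),\qquad z=2+\sqrt2\ \ (d=2),\qquad z=2+\sqrt3\ \ (d=3),\qquad z=4\ \ (d\ge4).
\]
No parameter of the model is assumed small. The critical dimension is therefore the predicted one, while the exponent differs from $2+d/2$.

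Our starting point is an idea of Bernardin, Gon\c calves, Jara and Simon \cite{BGJS}, which builds on \cite{BGJ}. They couple a conserved field to a field of higher degree through a Poisson equation. They then expand the terms which do not close in polynomials adapted to the product measure, and bound these terms by the Dirichlet form. One step suffices in \cite{BGJS} because the anharmonicity vanishes. We perform the step at every degree, with a crude substitute for the solution of the Poisson equation, localized where oscillation slightly dominates damping. This localization supplies the missing small parameter. Each step bounds the correlations at one wave number by those at a much larger one, and after finitely many steps the Dirichlet form suffices.

Section \ref{sec:model} defines the model and Section \ref{sec:results} contains the results. Section \ref{sec:tools} collects the estimates we need. The central bound is proved in Section \ref{sec:apriori}, and the two main theorems are deduced from it in Section \ref{sec:proofs}. Appendix \ref{app:heur} explains the exponent heuristically. The computations are in Appendices \ref{app:int} and \ref{app:hier}.

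\medskip

\textbf{Notations:} We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. The constant may depend on the model, on the degree $n$ of the kernels involved and on exponents that have been fixed. It never depends on the volume, the wave numbers, the spectral parameter or the test functions. Our small parameter is a wave number $\ve\in(0,1]$, and $A\prec B$ means that $A\lesssim\ve^{-\delta}B$ for every $\delta>0$.

\section{Model and notations}\label{sec:model}

\subsection{Dipole conserving lattice fluid}

Let $\Lambda=(\Z/N\Z)^d$ and let $\Delta$ be the nearest neighbor Laplacian on $\Lambda$. Let $V$ be a polynomial of even degree with positive leading coefficient, and fix $\gamma_r,\gamma_w>0$. We study the diffusion on $(\R^2)^\Lambda$ given by
\begin{equation}\label{eq:sde}
\begin{aligned}
dr&=\Delta w\,dt-\gamma_r\Delta^2V'(r)\,dt+\sqrt{2\gamma_r}\,\Delta\,d\mathcal W^r,\\
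dw&=-\Delta V'(r)\,dt-\gamma_w\Delta^2w\,dt+\sqrt{2\gamma_w}\,\Delta\,d\mathcal W^w,
\end{aligned}
\end{equation}
where $\mathcal W^r_x,\mathcal W^w_x$, $x\in\Lambda$, are independent Brownian motions. Each right-hand side is a Laplacian, so both fields and their dipole moments are locally conserved.

The terms without $\gamma_r,\gamma_w$ preserve $H=\sum_x\{V(r_x)+w_x^2/2\}$. For $d=1$, with $r_x=q_{x+1}-q_x$ and $w_x=p_x-p_{x+1}$, they are Hamilton's equations for the chain of \cite{GGRL},
\[
H=\sum_x\Big\{\tfrac12(p_{x+1}-p_x)^2+V(q_{x+1}-q_x)\Big\}.
\]
In any dimension they are Hamilton's equations for a density $r$ and a conjugate phase $\varphi$, with $w=\Delta\varphi$.

The process starts from its invariant product probability measure $d\nu\propto e^{-H}dr\,dw$, and $\E$ is the corresponding expectation. We write $\langle G\rangle=\int G\,d\nu$ and $\langle G,G'\rangle=\langle\overline GG'\rangle$. We assume
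\begin{equation}\label{eq:ass}
\langle r_x\rangle=0,\qquad\langle r_x^2\rangle=1,\qquad\mt:=\langle r_x^3\rangle\ne0.
\end{equation}
The first two conditions are a normalization. A Gibbs state at any temperature and pressure is reduced to this form by adding a linear term to $V$, making an affine change of $r$ and $w$, and rescaling time. The third says that the equation of state has non-zero curvature. If $V$ is not quadratic, then at each temperature it holds outside a discrete set of pressures, since the third cumulant is analytic in the pressure and not identically zero.

\subsection{The sound mode}

Wave numbers belong to $(2\pi/N)\Z^d$ modulo $2\pi\Z^d$ and are represented in $(-\pi,\pi]^d$. The symbol of $-\Delta$ is
\[
\omega(k)=2\sum_{j=1}^d(1-\cos k^j)\approx|k|^2 .
\]
We fix a wave number $K$ and always assume that
\begin{equation}\label{eq:adm}
0<\ve:=|K|\le1,\qquad N\ge\ve^{-4}.
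\end{equation}
The \textit{sound mode} and its correlation function are
\[
\psi=\frac1{\sqrt{2N^d}}\sum_{x\in\Lambda}e^{iK\cdot x}(r_x+iw_x),\qquad S_N(K,t)=\E\big[\overline{\psi(0)}\,\psi(t)\big].
\]
Thus $S_N(K,0)=1$. In the harmonic case with $\gamma_r=\gamma_w=\gamma$ one would have $S_N(K,t)=\exp\{i\omega(K)t-\gamma\omega(K)^2t\}$.

\subsection{Generator and Dirichlet form}

Let $\cI=\Lambda\times\{r,w\}$ and denote the coordinates by $u_\alpha$, $\alpha\in\cI$. Let $\partial_\alpha=\partial/\partial u_\alpha$, whose adjoint in $L^2(\nu)$ is $\partial_\alpha^*=-\partial_\alpha+\partial_\alpha H$. The generator of \eqref{eq:sde} is
\begin{equation}\label{eq:gen}
\cL=\sum_{\alpha,\beta\in\cI}M_{\alpha\beta}\,\partial_\alpha^*\partial_\beta,\qquad
M=\begin{pmatrix}-\gamma_r\Delta^2&-\Delta\\ \Delta&-\gamma_w\Delta^2\end{pmatrix}.
\end{equation}
In the orthonormal basis $\mathbf e_\sigma=(1,i\sigma)/\sqrt2$, $\sigma=\pm$, the symbol of $M$ is
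\begin{equation}\label{eq:symb}
\widehat M(k)=\operatorname{diag}\big(i\sigma\omega(k)\big)+\mathcal O(|k|^4).
\end{equation}
The Dirichlet form is
\[
\cD(G)=-\Re\langle G,\cL G\rangle\approx\sum_{\alpha\in\cI}\big\|(\Delta\partial G)_\alpha\big\|^2,
\]
where $\Delta$ acts on the site of the index $\alpha$.

The process does not explode, because $\cL H\le C_N(1+|H|)$. Moreover $C_c^\infty$ is a core for $\cL$ in $L^2(\nu)$, by the usual cutoff argument. Indeed, let $G\in L^2(\nu)$ be a weak solution of $(1-\cL^*)G=0$. By ellipticity it is smooth on almost every level set of $(\sum r_x,\sum w_x)$. Test the equation with $\chi(H/L)^2G$, where $\chi\in C_c^\infty(\R)$ equals one near zero. The Hamiltonian part drops out, and the gradient of $\chi(H/L)$ tends to zero uniformly as $L\to\infty$, so $G=0$. Computations below are made for functions in $C_c^\infty$ and extend to the domain of $\cL$ by density, derivatives under $\langle\cdot\rangle$ being integrated by parts.

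\section{Statement of the main results}\label{sec:results}

\subsection{Relaxation of the sound mode}

Assume \eqref{eq:ass} and \eqref{eq:adm}, and set
\[
z=\min\{2+\sqrt d,\,4\}.
\]

\begin{theo}[No damping in the time scale $|K|^{-a}$ with $a<z$]\label{theo:short}
For every $a\in(2,z)$,
\[
\sup_{0\le t\le|K|^{-a}}\E\Big[\big|\psi(t)-e^{i\omega(K)t}\psi(0)\big|^2\Big]\prec|K|^{(z-a)/4}.
\]
\end{theo}

\begin{theo}[Damping beyond the time scale $|K|^{-z}$]\label{theo:long}
The relaxation time
\[
T_N(K):=\int_0^{N^4}|S_N(K,t)|^2\,dt
\]
satisfies $T_N(K)\prec|K|^{-z}$.
\end{theo}

By Theorem \ref{theo:short}, $|S_N(K,t)|\ge1/2$ on $[0,|K|^{-a}]$ when $K$ is small. The two theorems therefore give the following.

\begin{cor}[Dynamical exponent]
Uniformly in $N\ge|K|^{-4}$,
\[
\lim_{K\to0}\frac{\log T_N(K)}{\log(1/|K|)}=\min\{2+\sqrt d,\,4\}.
\]
\end{cor}

\begin{rem}
The bounds are uniform in the volume. By Fatou's lemma, any pointwise limit of $S_N$ as $N\to\infty$ obeys the bound of Theorem \ref{theo:long} with the integral taken over $[0,\infty)$.
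\end{rem}

\begin{rem}
We identify the exponent, but not the scaling function or possible logarithmic corrections. The proof uses both $\gamma_r>0$ and $\gamma_w>0$. For $d\ge2$ a fracton fluid with vorticity has additional transverse modes. They are absent from \eqref{eq:sde} and may change the exponent.
\end{rem}

\subsection{Auxiliary correlation kernels}

For a complex number $\lambda$ with $\Re\lambda\ge N^{-4}$, let
\[
F=(\lambda-\cL)^{-1}\psi,\qquad R=R(\lambda)=\langle\psi,F\rangle=\int_0^\infty e^{-\lambda t}S_N(K,t)\,dt.
\]
The scalar product of the resolvent equation with $F$ gives
\begin{equation}\label{eq:energy}
\cD(F)+N^{-4}\|F\|^2\le\Re R\le|R|.
\end{equation}
For $n\ge1$ we introduce the symmetric kernel
\[
f_n(\alpha_1,\dots,\alpha_n)=\langle\partial_{\alpha_1}\cdots\partial_{\alpha_n}F\rangle .
\]
It is multiplied by $e^{iK\cdot x}$ when all sites are shifted by $x$. Any kernel $h$ on $\cI^n$ with this covariance can be written as
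\[
h=N^{-d/2}\int\widehat h(\bx)\bigotimes_{j=1}^n\big(e^{ik_j\cdot x_j}\mathbf e_{\sigma_j}\big)\,d\bx .
\]
Here $\bx=((\sigma_1,k_1),\dots,(\sigma_n,k_n))$ runs over the \textit{states of degree $n$}, that is, over $n$-tuples of \textit{particles} with $\sum k_j=K$, and $d\bx$ is $N^{-d(n-1)}$ times the counting measure. The map $h\mapsto\widehat h$ is an isometry from $\ell^2(\cI^n)$ to $L^2(d\bx)$. We drop the hats and write $(h,h')=\int\overline hh'\,d\bx$. We also write $\int dq=N^{-d}\sum_q$. Setting two sites equal in $h$ amounts to integrating over their wave numbers $q$ and $k-q$ at fixed $k$. The two states of degree one are denoted by $\pm$.

To a state we attach three symmetric weights:
\[
\mu=\max_j|k_j|,\qquad\zeta=\lambda-i\sum_j\sigma_j\omega(k_j),\qquad W=\mu^z+|\zeta|.
\]
Note that $\mu\ge\ve/n$. Finally we put $\cE=|R|+|f_1(+)|>0$ and
\[
X_n=\cE^{-1/2}\|W^{1/2}f_n\|,\qquad
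Y_n(s)=\cE^{-1/2}\|\mathbf 1_{\{\mu\ge s\}}\mu^{z/2}f_n\|,\qquad
\overline X_n=1+\sum_{l=1}^nX_l .
\]
The main theorems rest on the following bound.

\begin{theo}[A priori bound]\label{theo:apriori}
Let $d\le3$ and $|\lambda-i\omega(K)|\le\ve^2$. Then $X_n\prec1$ for every $n\ge1$.
\end{theo}

\section{Estimate tools}\label{sec:tools}

\subsection{Bounds by the Dirichlet form}

Let $\cP$ be the space of smooth functions on $\R$ which grow at most polynomially, together with all their derivatives.

\begin{lem}\label{lem:bessel}
Fix $p,l\ge0$, functions $\phi_1,\dots,\phi_p\in\cP$ and integers $j_1,\dots,j_p\ge1$. Define on $\cI^{p+l}$
\[
\cK_G=\mathbf 1_{\{\alpha_1,\dots,\alpha_p\text{ distinct}\}}
\Big\langle\prod_{i=1}^p\phi_i(u_{\alpha_i})\;\partial_{\alpha_1}^{j_1}\cdots\partial_{\alpha_p}^{j_p}\,\partial_{\beta_1}\cdots\partial_{\beta_l}G\Big\rangle .
\]
\begin{enumerate}[(i)]
\item We have $\|\cK_G\|^2\lesssim\|G\|^2$, and $\|\Delta_{\beta_i}\cK_G\|^2\lesssim\cD(G)$ for $1\le i\le l$.
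\item If $j_1=6$, then $\|\cK_G\|^2\lesssim\cD(G)+N^{-5}\|G\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) After integration by parts, each entry of $\cK_G$ is the average of $G$ times a product of one-variable functions, one for each index that occurs. Each factor is in the range of $\partial^*$, hence centered, and is taken from a fixed finite subset of $\cP$. Two such products are orthogonal unless they involve the same set of indices, and each set comes from a bounded number of tuples. Their Gram matrix thus has bounded norm, which is the first inequality. For the second, apply the first, with $l-1$ in place of $l$, to $(\Delta\partial G)_{\beta_i}$ and sum over $\beta_i$.

(ii) Since $5d>4$, the sum $N^{-5d}\sum_{\bq\ne0}|\bq|^{-4}$ over the wave numbers of $\Lambda^5$ is bounded. Fourier inversion and the Cauchy--Schwarz inequality give, for every function $g$ on $\Lambda^5$,
\[
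\sup|g|^2\lesssim\sum_{i=1}^5\|\Delta_ig\|^2+N^{-5d}\|g\|^2 .
\]
Replace $\partial_{\alpha_1}^6$ by $\partial_{\alpha_1}\partial_{\beta_1'}\cdots\partial_{\beta_5'}$, with free indices $\beta_i'$ of the same type as $\alpha_1$. The new kernel is covered by (i), and $\cK_G$ is its value at $\beta_1'=\dots=\beta_5'=\alpha_1$. Apply the last display in the variables $\beta'$ and sum over the other indices.
\end{proof}

Taking $p=0$ and using \eqref{eq:energy}, we obtain
\begin{equation}\label{eq:bare}
\|\mu^2f_n\|^2\lesssim|R|\le\cE .
\end{equation}
Theorem \ref{theo:apriori} improves the weight $\mu^4$ in this bound to $\mu^z+|\zeta|$.

\subsection{Expansion of one-site functions}

For functions of one variable $r$ with law proportional to $e^{-V}dr$, write $\partial^*=-d/dr+V'$. The next lemma iterates Stein's equation \cite{St}. Together with Lemma \ref{lem:bessel}(ii), it plays the role of the second order Boltzmann--Gibbs principle of \cite{GJ}.

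\begin{lem}\label{lem:stein}
Every centered $\phi\in\cP$ can be written as
\[
\phi=\sum_{j=1}^5a_j(\partial^*)^j1+(\partial^*)^6\widetilde\phi,\qquad\widetilde\phi\in\cP,\quad a_1=\langle r\phi\rangle .
\]
\end{lem}

\begin{proof}
For $g\in\cP$ set
\[
\cT g(r)=e^{V(r)}\int_r^\infty(g-\langle g\rangle)e^{-V}=-e^{V(r)}\int_{-\infty}^r(g-\langle g\rangle)e^{-V}.
\]
This function grows at most polynomially, because $V'(r)\operatorname{sgn}(r)\ge1$ for large $|r|$. It satisfies $g=\langle g\rangle+\partial^*\cT g$, and differentiating this identity shows that $\cT g\in\cP$. Iteration gives the expansion, with $a_j=\langle\cT^j\phi\rangle$ and $\widetilde\phi=\cT^6\phi$. Finally $\langle\cT\phi\rangle=\langle r\,\partial^*\cT\phi\rangle=\langle r\phi\rangle$.
\end{proof}

\subsection{Splitting of a particle}

Until the end of Section \ref{sec:apriori}, and in Appendices \ref{app:int} and \ref{app:hier}, we assume that $d\le3$ and $|\lambda-i\omega(K)|\le\ve^2$. Then
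\begin{equation}\label{eq:z}
3\le z<4,\qquad d<z,\qquad\frac{d-1}{z-1}=z-3,\qquad W\lesssim\mu^2 .
\end{equation}
Write a state of degree $n$ as $\bx=(\by,(\sigma,k))$. Splitting its last particle produces the states of degree $n+1$
\[
\bx'=\big(\by,(\sigma',q),(\sigma'',k-q)\big).
\]
They satisfy $\mu(\bx')\ge\mu(\bx)/2$. Integrals in $q$ of functions of $\bx'$ include the sum over $\sigma',\sigma''$. We call $\bx$ \textit{resonant} if $|\zeta(\bx)|\le\omega(k)/4$.

\begin{lem}\label{lem:int}
For every state $\bx$ we have $\mu(\bx)^2\int\mu(\bx')^{-z}dq\lesssim1$. If $\bx$ is resonant, then also
\begin{equation}\label{eq:res}
|k|^4\int\frac{dq}{W(\bx')}\prec|k|^z .
\end{equation}
\end{lem}

This lemma is proved in Appendix \ref{app:int}. It yields a substitute for the graded sector condition of \cite{SVY}.

\begin{cor}\label{cor:sector}
For functions $g$ of degree $n$ and $g'$ of degree $n+1$,
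\begin{multline*}
\iint\big(|k|^2+|\zeta(\bx)|\big)\,|g(\bx)|\,|g'(\bx')|\,dq\,d\bx\\
\prec\|\mu^{z/2}g\|\,\|W^{1/2}g'\|+\|W^{1/2}g\|\,\|\mu^{z/2}g'\| .
\end{multline*}
\end{cor}

\begin{proof}
Apply the Cauchy--Schwarz inequality in $q$ and then in $\bx$. On resonant states $|k|^2+|\zeta|\lesssim|k|^2$, and \eqref{eq:res} gives the first term. On the other states $(|k|^2+|\zeta|)^2\lesssim|\zeta|\mu^2$, and the first bound of Lemma \ref{lem:int} gives the second term.
\end{proof}

\section{Proof of the a priori bound}\label{sec:apriori}

We first write the hierarchy satisfied by the kernels $f_n$. Define an operator $B$, which raises the degree by one, by
\[
(Bg)\big(\by,(\sigma',q),(\sigma'',k-q)\big)=\omega(k)\sum_{\sigma=\pm}i\sigma\,g\big(\by,(\sigma,k)\big).
\]
Put $b_n=-2^{-5/2}n(n-1)\mt$. Then $b_1=0$, and $b_n\ne0$ for $n\ge2$ by \eqref{eq:ass}.

\begin{prop}\label{prop:hier}
Let $n\ge1$ and $s\ge0$. For every symmetric $h$ of degree $n$ supported in $\{\mu\ge s\}$,
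\begin{multline*}
\Big|(h,\zeta f_n)-b_n(h,Bf_{n-1})-\mathbf 1_{\{n=1\}}\overline{h(+)}\Big|\\
\prec\cE^{1/2}\Big\{\|\mu^{z/2}h\|\,\overline X_{5n}+\|W^{1/2}h\|\,Y_{n+1}(s/2)\Big\},
\end{multline*}
uniformly in $s$.
\end{prop}

We prove this proposition in Appendix \ref{app:hier}.

\subsection{Strategy of the proof of Theorem \ref{theo:apriori}}

We use Proposition \ref{prop:hier} with two test functions. The first shows that the weight $|\zeta|$ costs no more than the weight $\mu^z$.

\begin{prop}\label{prop:phase}
For every $n\ge1$,
\[
X_n^2\prec\overline X_{5n}\Big(1+\sum_{l=1}^{n+1}Y_l(0)\Big).
\]
\end{prop}

The second moves the estimate to larger wave numbers.

\begin{prop}\label{prop:cascade}
Fix $n\ge1$ and $\delta>0$, and let $\eta=\ve^\delta$. Uniformly in $s\in(0,1]$,
\[
Y_n(s)\prec\eta^{-3/2}+\eta^{-1}\sum_{l=n}^{n+2}Y_l(s^{3/4})+\eta^{(4-z)/2}\,\overline X_{5n+5}.
\]
\end{prop}

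Let us deduce the theorem. For a non-negative function $U$ of $(N,K,\lambda)$, let $\mathfrak e(U)$ be the infimum of the numbers $a\ge0$ such that $U\lesssim\ve^{-a}$ for all admissible values of these parameters. Set
\[
\Theta=\sup_{n\ge1}\mathfrak e(X_n),\qquad\vartheta(v)=\sup_{n\ge1}\mathfrak e\big(Y_n(\ve^v)\big),\quad v>0 .
\]
By \eqref{eq:bare} and \eqref{eq:z},
\begin{equation}\label{eq:crude}
X_n\lesssim\ve^{-1},\qquad Y_n(s)\lesssim s^{-1/2}\quad(0<s\le1).
\end{equation}
The constants depend on $n$ but the exponents do not. Hence $\Theta\le1$ and $\vartheta(v)\le v/2$.

We have $Y_n(0)=Y_n(\ve^2)$ as soon as $\ve\le1/n$. Proposition \ref{prop:phase} therefore gives $2\Theta\le\Theta+\vartheta(2)$, that is,
\begin{equation}\label{eq:theta}
\Theta\le\vartheta(2).
\end{equation}
Proposition \ref{prop:cascade} gives, for all $v,\delta>0$,
\[
\vartheta(v)\le\max\Big\{\tfrac32\delta,\ \ \delta+\vartheta\big(\tfrac34v\big),\ \ \Theta-\tfrac{4-z}2\delta\Big\}.
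\]
Suppose that $\Theta>0$. Choosing $\delta$ small, we see that $\vartheta(3v/4)<\Theta$ implies $\vartheta(v)<\Theta$. But $\vartheta(2(3/4)^j)<\Theta$ for large $j$. After $j$ steps we get $\vartheta(2)<\Theta$, which contradicts \eqref{eq:theta}. Thus $\Theta=0$, which is Theorem \ref{theo:apriori}.

\subsection{Proof of Proposition \ref{prop:phase}}

Take $h=(\zeta/|\zeta|)f_n$ and $s=0$ in Proposition \ref{prop:hier}. This is the analogue of testing a parabolic equation with the Hilbert transform in time of its solution, a device which goes back to Kaplan \cite{Ka}. We have $|h|=|f_n|$ and
\[
\cE X_n^2=\cE\,Y_n(0)^2+(h,\zeta f_n).
\]
The source term is at most $|f_1(+)|\le\cE$. For $n\ge2$, Corollary \ref{cor:sector} gives
\[
|(h,Bf_{n-1})|\prec\cE\big\{Y_{n-1}(0)X_n+X_{n-1}Y_n(0)\big\}.
\]
The right-hand side of Proposition \ref{prop:hier} equals $\cE\{Y_n(0)\overline X_{5n}+X_nY_{n+1}(0)\}$. Since $Y_n(0)\le X_n$, the result follows.

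\subsection{Proof of Proposition \ref{prop:cascade}}

By \eqref{eq:crude} we may assume that $\ve$ is small, and the region $\mu\ge\eta^3$ contributes $\mathcal O(\eta^{-3/2})$ to $Y_n(s)$. The rest is covered by $\mathcal O(\log(1/\ve))$ shells $\{\kappa\le\mu<2\kappa\}$ with
\[
\max\{s,\ve/n\}\le\kappa\le\eta^3 .
\]
Fix one of them. By symmetry of $f_n$, it is enough to treat the states $\bx=(\by,(\sigma,k))$ of the shell for which $|k|=\mu$. Those which are not resonant have $W\gtrsim\kappa^2$, and contribute at most a constant times
\begin{equation}\label{eq:nonres}
\kappa^{z/2-1}X_n\le\eta^{(4-z)/2}X_n .
\end{equation}
Let $A$ be the set of the resonant ones. It remains to bound
\[
y:=\cE^{-1/2}\kappa^{z/2}\|\mathbf 1_Af_n\|,
\]
which we may assume to be positive. For $\bx\in A$, let $\overline\bx=(\by,(-\sigma,k))$. Then $|\zeta(\overline\bx)|\ge\omega(k)$. In particular $\overline\bx\notin A$ and $W(\overline\bx)\gtrsim\kappa^2$.

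\subsubsection*{The test function}
Let $Q=(\eta\kappa)^{1/(z-1)}$. Since $Q\ge(\eta\kappa)^{1/2}\ge\kappa^{2/3}$, for small $\ve$ we have $2\kappa\le\kappa^{3/4}\le Q/2\le1/6$. By \eqref{eq:z},
\begin{equation}\label{eq:Q}
Q^z=\eta\kappa Q,\qquad\kappa^3Q^{d-1}=\eta^{z-3}\kappa^z .
\end{equation}
Define a function of degree $n+1$ by
\[
h_0\big(\by,(+,q),(-,k-q)\big)=\mathbf 1_{\{Q\le|q|\le2Q\}}\sum_{\sigma=\pm}i\sigma\,(\mathbf 1_Af_n)\big(\by,(\sigma,k)\big),
\]
and by $h_0=0$ for the other values of the last two signs. At most one term of the sum is non-zero. Let $h$ be the average of $h_0$ over the permutations of the $n+1$ particles. Then
\[
\|h\|\le\|h_0\|\approx Q^{d/2}\|\mathbf 1_Af_n\|.
\]
On the support of $h_0$ we have $|\omega(q)-\omega(k-q)|\lesssim\kappa Q$. Hence, on the support of $h$,
\[
Q\le\mu\le3Q,\qquad\mu^z\approx\eta\kappa Q,\qquad W\lesssim\kappa Q .
\]
Put $J=(\cE\kappa Q)^{1/2}\|h_0\|$. These bounds give $|(h,\zeta f_{n+1})|\lesssim J\eta^{-1/2}Y_{n+1}(Q)$. Since $b_{n+1}\ne0$, Proposition \ref{prop:hier} in degree $n+1$ yields
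\begin{equation}\label{eq:up}
|(h,Bf_n)|\prec J\Big\{\eta^{-1/2}Y_{n+1}(Q)+Y_{n+2}(Q/2)+\eta^{1/2}\,\overline X_{5n+5}\Big\}.
\end{equation}

We now bound the left-hand side from below. Since $f_n$ is symmetric,
\begin{equation}\label{eq:pairs}
(h,Bf_n)=\binom{n+1}2^{-1}\sum_{i<j}(h_0,B_{ij}f_n),
\end{equation}
where $B_{ij}$ is defined like $B$, with particles $i$ and $j$ in place of the last two.

\subsubsection*{The pair $(n,n+1)$}
Let $v_Q=N^{-d}\#\{q:Q\le|q|\le2Q\}\approx Q^d$. Then
\[
(h_0,Bf_n)=v_Q\int_A\omega(k)\,\overline{f_n(\bx)}\,\big\{f_n(\bx)-f_n(\overline\bx)\big\}\,d\bx .
\]
The $L^2(A)$ norm of $\bx\mapsto f_n(\overline\bx)$ is $\mathcal O(\kappa^{-1}\cE^{1/2}X_n)$. By the second identity in \eqref{eq:Q}, there are constants $c,C>0$ such that
\begin{equation}\label{eq:low}
|(h_0,Bf_n)|\ge J\,\eta^{(z-3)/2}\big\{cy-C\kappa^{z/2-1}X_n\big\}.
\end{equation}

\subsubsection*{The other pairs}
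For these $i\le n-1$, so $|k_i|\le2\kappa$ and $|k_i+k_j|\lesssim Q$ on the support of $h_0$. The state at which $f_n$ is evaluated still contains one of the last two particles, and so has $\mu\ge Q/2$. When that state is fixed, the only free wave number is $k_i$, and it ranges over a set of measure $\mathcal O(\kappa^d)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:off}
\begin{aligned}
|(h_0,B_{ij}f_n)|&\lesssim\|h_0\|\,Q^2\kappa^{d/2}Q^{-z/2}\,\cE^{1/2}Y_n(Q/2)\\
&=J\,\eta^{-1/2}\,Q\kappa^{d/2-1}\,Y_n(Q/2).
\end{aligned}
\end{equation}
Here $Q\kappa^{d/2-1}\le1$. This is clear if $d\ge2$, and for $d=1$ it follows from $Q=(\eta\kappa)^{1/2}$.

\subsubsection*{Conclusion}
Combine \eqref{eq:up}--\eqref{eq:off} and divide by $J\eta^{(z-3)/2}$. With \eqref{eq:nonres} and $z<4$ we get
\[
y\prec\eta^{-1}\sum_{l=n}^{n+2}Y_l(Q/2)+\eta^{(4-z)/2}\,\overline X_{5n+5}.
\]
Since $Q/2\ge s^{3/4}$, summing over the shells proves the proposition.

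\section{Proof of the relaxation estimates for the sound mode}\label{sec:proofs}

In this section $d\ge1$ and $\Re\lambda\ge N^{-4}$ are arbitrary, and $\zeta_0=\lambda-i\omega(K)$.

\subsection{The equation in degree one}

By \eqref{eq:gen} and \eqref{eq:symb},
\[
\lambda R-1=\langle\psi,\cL F\rangle=i\omega(K)f_1(+)+\mathcal O(\ve^4\|f_1\|).
\]
With \eqref{eq:bare} this gives
\begin{equation}\label{eq:one}
|\zeta_0R-1|\lesssim\ve^2|R-f_1(+)|+\ve^2|R|^{1/2}.
\end{equation}
In $R=\langle\psi,F\rangle$ we write $w_x=\partial_{w_x}^*1$ and expand $r_x$ by Lemma \ref{lem:stein}, where $a_1=1$. The first order terms give $f_1(+)$. The sixth order term is bounded by Lemma \ref{lem:bessel}(ii) and \eqref{eq:energy}. Therefore
\begin{equation}\label{eq:Rf}
|R-f_1(+)|\lesssim\sum_{j=2}^5\int|f_j|\,d\bx+|R|^{1/2}.
\end{equation}
In degree $j\ge2$ we have $\int\mu^{-4}d\bx\lesssim\ve^{-3}$, and $\int\mu^{-4}d\bx\prec1$ if $d\ge4$. Hence \eqref{eq:bare} implies
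\begin{equation}\label{eq:Rf2}
|R-f_1(+)|\lesssim\ve^{-3/2}|R|^{1/2},\qquad\text{and}\qquad|R-f_1(+)|\prec|R|^{1/2}\quad\text{if }d\ge4 .
\end{equation}
We also use Bochner's theorem: $S_N(K,t)=\int e^{i\xi t}\varrho(d\xi)$ for a probability measure $\varrho$ on $\R$, so that $R(\lambda)=\int(\lambda-i\xi)^{-1}\varrho(d\xi)$.

\subsection{Proof of Theorem \ref{theo:long}}

We claim that, uniformly in $\Re\lambda\ge N^{-4}$,
\begin{equation}\label{eq:sup}
|R(\lambda)|\prec\ve^{-z}.
\end{equation}
There are three cases.
\begin{enumerate}[I)]
\item Let $d\ge4$. Then \eqref{eq:bare} and \eqref{eq:Rf2} give $|R|\lesssim\ve^{-2}|R|^{1/2}$, so $|R|\lesssim\ve^{-4}$.
\item Let $d\le3$ and $|\zeta_0|\ge\ve^2$. Then \eqref{eq:one} and \eqref{eq:Rf2} give $\ve^2|R|\lesssim1+\ve^{1/2}|R|^{1/2}$, so $|R|\lesssim\ve^{-3}\le\ve^{-z}$.
\item Let $d\le3$ and $|\zeta_0|\le\ve^2$. By \eqref{eq:Rf2}, $\cE\lesssim|f_1(+)|+\ve^{-z}$. Theorem \ref{theo:apriori} gives $\ve^z|f_1(+)|^2\prec\cE$. Together these imply $|R|\le\cE\prec\ve^{-z}$.
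\end{enumerate}

Let $b=N^{-4}$. The Fourier transform of $t\in\R\mapsto e^{-b|t|}\int e^{i\xi t}\varrho(d\xi)$ is $2\Re R(b+i\,\cdot)$. It is non-negative and has integral $2\pi$. By Plancherel's identity,
\[
\int_0^\infty e^{-2bt}|S_N(K,t)|^2dt=\frac1\pi\int_\R\big(\Re R(b+i\xi)\big)^2d\xi\le\sup_\xi|R(b+i\xi)|.
\]
The theorem now follows from \eqref{eq:sup}.

\subsection{Proof of Theorem \ref{theo:short}}

Let $\tau=\ve^{-a}$ and $\lambda=\tau^{-1}+i\omega(K)$, so that $\zeta_0=\tau^{-1}\ge N^{-4}$ and $|R|\le\tau$. We have $\min\{4,v\}\le5v/(1+v)$ for $v\ge0$. Hence, for $t\le\tau$,
\begin{align*}
\E\Big[\big|\psi(t)-e^{i\omega(K)t}\psi(0)\big|^2\Big]
&\le5\int\frac{\tau^2(\xi-\omega(K))^2}{1+\tau^2(\xi-\omega(K))^2}\,\varrho(d\xi)\\
&=5\Re(1-\zeta_0R).
\end{align*}
If $d\ge4$, then \eqref{eq:one} and \eqref{eq:Rf2} give $|1-\zeta_0R|\prec\ve^{(4-a)/2}$, which is enough.

Let $d\le3$. We may assume that $\ve$ is small. Since $a>2$, Theorem \ref{theo:apriori} applies and the state $(+,K)$ is resonant. By \eqref{eq:res},
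\[
\ve^2\int|f_2|\,d\bx\prec\ve^{z/2}\cE^{1/2}X_2 .
\]
In degree $j\ge3$ we have $\int\mu^{-z}d\bx\prec\ve^{\min\{2d,z\}-z}$. Since $\min\{2d,z\}\ge2\sqrt d=2z-4$, we get in the same way $\ve^2\int|f_j|\,d\bx\prec\ve^{z/2}\cE^{1/2}X_j$. Thus \eqref{eq:one}, \eqref{eq:Rf} and Theorem \ref{theo:apriori} give
\[
|1-\zeta_0R|\prec\ve^{z/2}\cE^{1/2}.
\]
Finally, \eqref{eq:Rf2} and $z\ge3$ give $\cE\lesssim\tau+\ve^{-z/2}\tau^{1/2}\lesssim\ve^{-(z+a)/2}$. Hence $|1-\zeta_0R|\prec\ve^{(z-a)/4}$, as required.

\appendix

\section{Mode coupling heuristics}\label{app:heur}

This appendix is heuristic and is not used in the proofs. The value $2+d/2$ results from balancing $\partial_t\psi$ against $\Delta(\psi^2)$ when $\psi$ is a white noise. This ignores the oscillation at frequency $|k|^2$, which is faster than the damping and, unlike a drift, cannot be removed by a change of frame.

A wave $k$ is coupled, with amplitude $|k|^2$, to the pairs $(+,q)$, $(-,k-q)$. For $|q|\gg|k|$ such a pair has frequency of order $k\cdot q$ and damping rate $|q|^z$. Self-consistency requires
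\[
|k|^z\approx|k|^4\int\frac{|q|^z}{(k\cdot q)^2+|q|^{2z}}\,dq .
\]
The integral is dominated by $|q|\approx|k|^{1/(z-1)}$, where the mean free path of the short waves equals the wavelength $1/|k|$. This is the crossover between the regimes of sound absorption of Landau--Rumer \cite{LR} and Akhiezer \cite{A}. We obtain $z=3+(d-1)/(z-1)$, that is, $(z-2)^2=d$. A self-consistency of the same kind is behind the golden mean exponent predicted in \cite{SS,PSSS}.

\section{Integral estimates: proof of Lemma \ref{lem:int}}\label{app:int}

Since $\mu(\bx')\gtrsim\mu(\bx)+|q|$, $N\mu(\bx)\gtrsim1$ and $d<z$, we have $\int\mu(\bx')^{-z}dq\lesssim\mu(\bx)^{d-z}$. The first assertion follows because $2+d-z=d-\sqrt d\ge0$.

We turn to \eqref{eq:res}. Write $q=k/2+p$ and fix a small constant $c_0>0$. Where $|k|\ge c_0$ or $|p|\ge c_0$ we have $W(\bx')\gtrsim1$, and the contribution is $\mathcal O(|k|^4)$. Elsewhere we use
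\[
W(\bx')\gtrsim\ve^z+|p|^z+|\Im\zeta(\bx')| .
\]
The right-hand side is Lipschitz in $p$ and, by \eqref{eq:adm}, at least $1/N$. The normalized sum of its inverse is therefore comparable to the Lebesgue integral, which we now estimate.

\begin{enumerate}[(i)]
\item \textsc{Opposite signs.} If $\sigma'=-\sigma''$, then $\Im\zeta(\bx')$ is a constant plus or minus
\[
\omega(k/2+p)-\omega(k/2-p)=4\sum_j\sin(k^j/2)\sin p^j .
\]
Choose $j$ such that $|k^j|$ is maximal. The derivative in $p^j$ has constant sign and modulus $\gtrsim|k|$. Let $q_*=|k|^{1/(z-1)}$. Integrating first in $p^j$, we see that the region $|p|\le q_*$ contributes at most a constant times $q_*^{d-1}|k|^{-1}\log(2/\ve)$. The region $|p|\ge q_*$ contributes at most
\[
\int_{|p|\ge q_*}|p|^{-z}dp\lesssim q_*^{d-z}=q_*^{d-1}|k|^{-1}.
\]
By \eqref{eq:z}, $|k|^3q_*^{d-1}=|k|^z$.

\item \textsc{Equal signs.} If $\sigma'=\sigma''$, we use
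\[
\omega(k/2+p)+\omega(k/2-p)=2\omega(k/2)+|v|^2,\qquad v^j=\sqrt{8\cos(k^j/2)}\,\sin(p^j/2).
\]
The map $p\mapsto v$ is bi-Lipschitz on $\{|p|\le c_0\}$, uniformly in $|k|\le c_0$. We have $|\Im\zeta(\bx')|=\big||v|^2-b\big|$, where
\[
b=\sigma'\big(\Im\zeta(\bx)+\sigma\omega(k)\big)-2\omega(k/2).
\]
For $c_0$ small, $2\omega(k/2)\le\frac58\omega(k)$. Since $\bx$ is resonant, $|b|\ge\omega(k)/8$. In polar coordinates,
\[
\int_{|v|\lesssim1}\frac{dv}{\ve^z+\big||v|^2-b\big|}\prec
\begin{cases}|b|^{-1/2},&d=1,\\ 1,&d=2,3.\end{cases}
\]
After multiplication by $|k|^4$ this is $\mathcal O(|k|^3)$ for $d=1$ and $\mathcal O(|k|^4)$ for $d=2,3$. Both are $\mathcal O(|k|^z)$.
\end{enumerate}

\section{Proof of Proposition \ref{prop:hier}}\label{app:hier}

\subsection{Testing against product measures}

For $m\in\R^\cI$ near zero, let $\langle\cdot\rangle_m$ be the average for the product probability measure proportional to $\exp(\sum\theta_\alpha u_\alpha)\,d\nu$, where $\theta_\alpha$ is chosen so that $\langle u_\alpha\rangle_m=m_\alpha$. Thus
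\[
\theta_\alpha=m_\alpha\quad\text{(type $w$)},\qquad
\theta_\alpha=m_\alpha-\tfrac12\mt m_\alpha^2+\mathcal O(m_\alpha^3)\quad\text{(type $r$)}.
\]
The operator $\partial_\alpha$ multiplies the density of this measure by $\theta_\alpha$. By \eqref{eq:gen}, the resolvent equation becomes
\begin{equation}\label{eq:tilt}
\lambda\langle F\rangle_m-\sum_{\alpha,\beta}\theta_\alpha M_{\alpha\beta}\langle\partial_\beta F\rangle_m=\langle\psi\rangle_m .
\end{equation}
We use \eqref{eq:tilt} only as an identity of formal power series in $m$. We take its homogeneous part of degree $n$, multiply by $n!$, and replace $m^{\otimes n}$ by the symmetric tensor $\overline h$. The right-hand side is linear in $m$ and gives $\mathbf 1_{\{n=1\}}\overline{h(+)}$.

\subsection{Reduction to the kernels $f_l$}

The density of one coordinate has the form $1+\sum_{\ell\ge1}m_\alpha^\ell P_\ell(u_\alpha)/\ell!$, where $P_\ell$ is a centered polynomial and $\langle u_\alpha P_\ell\rangle=\mathbf 1_{\{\ell=1\}}$. For the type $w$, $P_\ell=(\partial^*)^\ell1$ is a Hermite polynomial. For the type $r$, Lemma \ref{lem:stein} gives
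\[
P_\ell=\sum_{j=1}^5a_{\ell,j}(\partial^*)^j1+(\partial^*)^6\widetilde P_\ell,\qquad a_{\ell,1}=\mathbf 1_{\{\ell=1\}} .
\]
Because of the value of $a_{\ell,1}$, there are coefficients $c_{\ell,j}$ such that, as formal series in two scalar variables,
\[
1+\sum_{\ell\ge1}\sum_{j=1}^5a_{\ell,j}\frac{m^\ell}{\ell!}t^j=e^{mt+c(m,t)},\qquad
c(m,t)=\sum_{\ell\ge1}\sum_{j=2}^{5\ell}c_{\ell,j}m^\ell t^j .
\]
Take the product over the coordinates and integrate by parts. This gives
\begin{equation}\label{eq:exp}
\langle G\rangle_m=\Big\langle\exp\Big\{\sum_\alpha m_\alpha\partial_\alpha+\sum_{\alpha\text{ of type }r}c(m_\alpha,\partial_\alpha)\Big\}G\Big\rangle+\rho_G(m),
\end{equation}
where $\rho_G$ collects the terms containing at least one factor $\widetilde P_\ell$.

Once we fix which of its indices coincide, each Taylor coefficient of $\rho_F$ is a finite sum of kernels as in Lemma \ref{lem:bessel}(ii). The same holds for $\rho_{\partial_\beta F}$, with $\beta$ as an additional index. By \eqref{eq:energy}, all these kernels have $\ell^2$ norm $\mathcal O(\cE^{1/2})$. In \eqref{eq:tilt} they are paired either with $\lambda\overline h$, or with the tensor obtained by setting some indices of $\overline h$ equal and applying the transpose of $M$ in that common index. Both tensors have norm $\mathcal O(\|\mu^2h\|)$, since $|\lambda|\lesssim\mu^2$ and $\|\widehat M(k)\|\lesssim|k|^2$. The remainders $\rho$ thus contribute $\mathcal O(\cE^{1/2}\|\mu^{z/2}h\|)$.

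\subsection{Power counting}

Insert the first term of \eqref{eq:exp} in \eqref{eq:tilt} and expand. In degree $n$ we get finitely many terms, with coefficients independent of $N$. Each is a product of at most $n$ \textit{vertices} of the forms
\[
\sum_\alpha m_\alpha\partial_\alpha,\qquad
\sum_\alpha m_\alpha^\ell\partial_\alpha^j\quad(\ell\ge1,\ j\ge2),\qquad
\sum_{\alpha,\beta}m_\alpha^\ell M_{\alpha\beta}\partial_\beta\quad(\ell\ge1).
\]
The index $\alpha$ is restricted to the type $r$ in the second form, and in the third when $\ell\ge2$. A term contains either one vertex of the third form, or none and the factor $\lambda$. It pairs $h$ with one kernel $f_l$, where $1\le l\le5n$.

Let $I_h$ be the number of factors $m$ minus the number of vertices, and let $I_f$ be the number of derivatives minus the number of vertices. In Fourier variables each vertex carries the same total wave number on the side of $h$ and on the side of $f_l$. Denote these totals by $\mathbf k$, and their largest modulus by $\overline\mu$. They sum to $K$, so $\overline\mu\ge\ve/n$. Given $\mathbf k$, there remain $I_h$ free wave numbers $\bq$ in $h$ and $I_f$ free wave numbers $\bq'$ in $f_l$. The factor $\lambda$ or $\widehat M$ is $\mathcal O(\overline\mu^2)$. The term is thus bounded by a constant times
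\[
\int\overline\mu^2\Big(\int|h|\,d\bq\Big)\Big(\int|f_l|\,d\bq'\Big)d\mathbf k,
\]
where the signs are summed over. On the side of $h$ we have $\mu\gtrsim\overline\mu+|\bq|$, whence
\[
\int\mu^{-z}d\bq\prec\overline\mu^{\,\min\{dI_h,z\}-z},
\]
and likewise on the side of $f_l$. By the Cauchy--Schwarz inequality the term is $\prec\|\mu^{z/2}h\|\,\|\mu^{z/2}f_l\|$, provided that
\begin{equation}\label{eq:count}
\min\{dI_h,z\}+\min\{dI_f,z\}\ge2z-4=2\sqrt d .
\end{equation}
If $I_h+I_f\ge2$, the left-hand side is at least $\min\{2d,z\}$, and \eqref{eq:count} holds. The same bound holds, for all $I_h$ and $I_f$, for the part $\mathcal O(|k|^4)$ of \eqref{eq:symb}, since $\overline\mu^2$ is then replaced by $\overline\mu^4\lesssim\overline\mu^z$. All these contributions are $\prec\cE^{1/2}\|\mu^{z/2}h\|\,\overline X_{5n}$.

\subsection{The remaining terms}

We are left with $I_h+I_f\le1$, and with $\widehat M(k)$ replaced by $\operatorname{diag}(i\sigma\omega(k))$.

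\begin{enumerate}[I)]
\item The terms with $I_h=I_f=0$ add up to $(h,\zeta f_n)$.

\item If $I_h=1$ and $I_f=0$, there are $n-2$ vertices of the first form, and one of the third form with $\ell=2$. The coefficient is $n(n-1)\mt/2$. The three projections on the type $r$ each give a factor $2^{-1/2}$. This term is $-b_n(h,Bf_{n-1})$.

\item If $I_h=0$ and $I_f=1$, there is one vertex of the second form, with $(\ell,j)=(1,2)$. Let it act on the last particle $(\sigma,k)$ of the state $\bx$ at which $h$ is evaluated. The factor $\lambda$ and the vertices of the third form combine into
\[
\lambda-i\sum_{j<n}\sigma_j\omega(k_j)=\zeta(\bx)+i\sigma\omega(k).
\]
These terms add up to
\[
2^{-3/2}\,n\,c_{1,2}\iint\overline{h(\bx)}\,\big\{\zeta(\bx)+i\sigma\omega(k)\big\}f_{n+1}(\bx')\,dq\,d\bx .
\]
Only states with $\mu(\bx')\ge s/2$ occur. By Corollary \ref{cor:sector}, the modulus of this expression is
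\[
\prec\cE^{1/2}\big\{\|\mu^{z/2}h\|X_{n+1}+\|W^{1/2}h\|Y_{n+1}(s/2)\big\}.
\]
\end{enumerate}
This proves Proposition \ref{prop:hier}.

\begin{thebibliography}{99}

\bibitem{A} A. Akhiezer, On the absorption of sound in solids, \textit{J. Phys. USSR} \textbf{1} (1939).

\bibitem{BGJ} C. Bernardin, P. Gon\c calves and M. Jara, 3/4-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise, \textit{Arch. Ration. Mech. Anal.} \textbf{220} (2016).

\bibitem{BGJS} C. Bernardin, P. Gon\c calves, M. Jara and M. Simon, Nonlinear perturbation of a noisy Hamiltonian lattice field model: universality persistence, \textit{Comm. Math. Phys.} \textbf{361} (2018).

\bibitem{CET} G. Cannizzaro, D. Erhard and F. Toninelli, The stationary AKPZ equation: logarithmic superdiffusivity, \textit{Comm. Pure Appl. Math.} \textbf{76} (2023).

\bibitem{GGRL} P. Glorioso, J. Guo, J. F. Rodriguez-Nieva and A. Lucas, Breakdown of hydrodynamics below four dimensions in a fracton fluid, \textit{Nature Phys.} \textbf{18} (2022).

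\bibitem{GJ} P. Gon\c calves and M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \textit{Arch. Ration. Mech. Anal.} \textbf{212} (2014).

\bibitem{Ka} S. Kaplan, Abstract boundary value problems for linear parabolic equations, \textit{Ann. Scuola Norm. Sup. Pisa} \textbf{20} (1966).

\bibitem{KO} T. Komorowski and S. Olla, Diffusive propagation of energy in a non-acoustic chain, \textit{Arch. Ration. Mech. Anal.} \textbf{223} (2017).

\bibitem{LR} L. Landau and G. Rumer, \"Uber Schallabsorption in festen K\"orpern, \textit{Phys. Z. Sowjetunion} \textbf{11} (1937).

\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two, \textit{Comm. Math. Phys.} \textbf{244} (2004).

\bibitem{M} Q. Moulard, Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process, arXiv:2610.18847.

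\bibitem{PSSS} V. Popkov, A. Schadschneider, J. Schmidt and G. M. Sch\"utz, Fibonacci family of dynamical universality classes, \textit{Proc. Natl. Acad. Sci. USA} \textbf{112} (2015).

\bibitem{QV} J. Quastel and B. Valk\'o, Diffusivity of lattice gases, \textit{Arch. Ration. Mech. Anal.} \textbf{210} (2013).

\bibitem{SVY} S. Sethuraman, S. R. S. Varadhan and H.-T. Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes, \textit{Comm. Pure Appl. Math.} \textbf{53} (2000).

\bibitem{S} H. Spohn, Nonlinear fluctuating hydrodynamics for anharmonic chains, \textit{J. Stat. Phys.} \textbf{154} (2014).

\bibitem{SS} H. Spohn and G. Stoltz, Nonlinear fluctuating hydrodynamics in one dimension: the case of two conserved fields, \textit{J. Stat. Phys.} \textbf{160} (2015).

\bibitem{SQGLN} C. Stahl, M. Qi, P. Glorioso, A. Lucas and R. Nandkishore, Fracton superfluid hydrodynamics, \textit{Phys. Rev. B} \textbf{108} (2023).

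\bibitem{St} C. Stein, \textit{Approximate Computation of Expectations}, Institute of Mathematical Statistics, 1986.

\bibitem{Y} H.-T. Yau, $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process, \textit{Ann. of Math.} \textbf{159} (2004).

\end{thebibliography}

\end{document}
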